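# Optimal Separators for Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A balanced separator of an $n$-vertex graph is a set of vertices whose removal leaves components with at most $n/2$ vertices each. Alon, Seymour and Thomas proved in 1990 that $K_h$-minor-free graphs have balanced separators of size $O(h^{3/2}\sqrt n)$, and they conjectured the bound $O(h\sqrt n)$. Optimal padded decompositions recently led to $O(h\sqrt{n\log h})$, and their padding parameter $\Theta(\log h)$ cannot be lowered.

We prove the conjecture, and we find the separator in deterministic polynomial time. More generally, for arbitrary vertex costs $c$ we find a balanced separator of cost $O(h\|c\|_2)$. The main tool is an inequality that bounds the length of a group Steiner tree by the variance of Lipschitz functions. A related argument gives an $O(\sqrt{\log h})$-approximation for uniform sparsest cut in $K_h$-minor-free graphs, where padded decompositions give $O(\log h)$.

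## 1 Introduction

Divide-and-conquer algorithms break a graph into pieces along cheap cuts. In graphs that exclude the clique $K_h$ as a minor, a standard source of such cuts is a *padded decomposition*. This is a random partition into clusters of diameter at most $\Delta$ in which, for all small $\gamma$, each ball of radius $\gamma\Delta$ stays in one cluster with probability at least $e^{-\beta\gamma}$.

Klein, Plotkin and Rao [KPR93] obtained $\beta=O(h^3)$. Filtser et al. [FFI+25] obtained $\beta=O(\log \mathrm{tw})$ for graphs of treewidth $\mathrm{tw}$. Building on their ideas, Conroy and Filtser [CF25] obtained $\beta=O(\log h)$ for all $K_h$-minor-free graphs. The last two bounds are tight, and the applications inherit the logarithm. We show that it can be removed for balanced separators and reduced for uniform sparsest cut.

A set $S$ is a *balanced separator* of an $n$-vertex graph $G$ if every component of $G-S$ has at most $n/2$ vertices. Planar graphs have balanced separators of size $O(\sqrt n)$ [LT79]. For genus $g$ the optimal bound is $\Theta(\sqrt{gn})$ [GHT84]. Alon, Seymour and Thomas [AST90] proved the bound $O(h^{3/2}\sqrt n)$ for $K_h$-minor-free graphs and proposed the following.

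**Conjecture 1.1** ([AST90]). *Every $n$-vertex $K_h$-minor-free graph has a balanced separator of size $O(h\sqrt n)$.*

This order is best possible, since $K_h$ has genus $\Theta(h^2)$. Kawarabayashi and Reed [KR10] approached the conjecture through the graph minor structure theorem. Their bound is $O(h\sqrt n+f(h))$ for a very rapidly growing $f$ (see the discussion in [Le26]), so it has the conjectured order when $n$ is huge compared with $h$. Spalding-Jamieson [Spa25] came within polylogarithmic factors of $h$ for all $n$. To our knowledge the best previous bound is $O(h\sqrt{n\log h})$, which Le [Le26] proved using the decomposition of [CF25]. Our main result is Conjecture 1.1 in full.

**Theorem 1.2.** *Every $n$-vertex $K_h$-minor-free graph has a balanced separator of size $O(h\sqrt n)$, with an absolute implied constant.*

It is the unit case of the next theorem.

**Theorem 1.3.** *There is a deterministic polynomial-time algorithm that takes a graph $G=(V,E)$, an integer $h\ge2$, costs $c:V\to\mathbb R_{\ge0}$ and weights $\mu:V\to\mathbb R_{\ge0}$. It returns either a $K_h$ minor of $G$, or a set $S$ with*
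$$\sum_{v\in S}c(v)=O\Big(h\sqrt{\textstyle\sum_{v\in V}c(v)^2}\Big)$$
*such that every component of $G-S$ has weight at most $\mu(V)/2$.*

The exponent of the running time does not depend on $h$. Section 5 derives bounds on treewidth, clique minors in expanders, edge separators and flow congestion.

**Sparsest Cut.** Given edge capacities, the *uniform sparsest cut* problem asks for a set $A$ that minimizes the capacity leaving $A$ divided by $|A|\,|V\setminus A|$. Padded decompositions bound the gap of its linear relaxation by $O(\log\mathrm{tw})$ [FFI+25] and $O(\log h)$ [CF25]. For general graphs, Arora, Rao and Vazirani [ARV09] obtained the ratio $O(\sqrt{\log n})$ from the Goemans–Linial semidefinite relaxation. The following improves on both lines of work.

**Theorem 1.4.** *On $K_h$-minor-free graphs, the Goemans–Linial relaxation of uniform sparsest cut has integrality gap $O(\sqrt{\log h})$. A cut within this factor of the optimum can be found in expected polynomial time.*

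An $n$-vertex graph excludes $K_{n+1}$. The lower bound announced in [OAI26] therefore shows that this gap bound is tight up to a factor $O((\log\log h)^3)$.

**Short Trees.** We build a clique minor one branch set at a time. Each new branch set must touch up to $h$ earlier ones, and reaching them by separate paths costs a logarithmic factor. The key new step is to bound the length of the whole tree at once.

**Lemma 1.5** (Steiner inequality). *Let $\nu$ be a probability measure on the vertices of a connected graph with edge lengths. Suppose every $1$-Lipschitz real function has variance at most $\lambda^2$ under $\nu$. Then for all sets $U_1,\dots,U_q$ of positive measure, some tree that meets every $U_i$ has length at most*
$$\pi\lambda\Big(\sum_{i=1}^q\frac1{\nu(U_i)}\Big)^{1/2}.$$

In particular, $h$ sets of measure $1/h$ can be joined at an average cost of $O(\lambda)$ per set. The proof considers the shortest tree joining a root $v$ to a random subfamily of the sets. Its length is Lipschitz in $v$, and it does not depend on whether the sets containing $v$ were chosen. If many sets were expensive to add, Bessel's inequality would force a large variance. Theorem 1.4 also comes from the linear coefficients of a random Lipschitz function.

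**Related Techniques.** Maintaining a clique minor whose branch sets have small boundaries, and enlarging or dropping those sets, goes back to [AST90]. Charging cuts to the discarded volume is due to Plotkin, Rao and Smith [PRS94]. Krivelevich and Nenadov [KN21] built clique minors in expanders from small connected sets that meet many large sets. They used random walks, with bounds that depend on the degrees.

The interpolation in the proof of Lemma 1.5 resembles that of Ivanisvili, van Handel and Volberg [IvHV20]. In Theorem 1.4, the idea of making a random projection Lipschitz and then taking its linear part comes from the extension method of Marcus and Pisier [MP84].

## 2 Preliminaries

**Graphs.** For $W\subseteq V$, let $G[W]$ be the induced subgraph, and let $N(W)$ be the set of vertices outside $W$ with a neighbor in $W$. A $K_q$ minor consists of $q$ disjoint connected vertex sets, called *branch sets*, with an edge between every two. Running times count arithmetic operations.

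**Costs and Volume.** Write $c(X)=\sum_{v\in X}c(v)$ and $\mathrm{vol}(X)=\sum_{v\in X}c(v)^2$. Let $n$ be the number of vertices of the original input. Until the final step of the proof of Theorem 1.3, we assume
$$\mathrm{vol}(V)=1,\qquad c(v)^2\ge \frac1{2n}\quad\text{for all }v\in V. \tag{1}$$
We also put $r=1/h$. For nonempty $W$, let $\nu_W$ be the probability measure on $W$ proportional to volume. Note that $\nu_W(X)\ge\mathrm{vol}(X)$ for $X\subseteq W$.

Give an edge $uv$ the length $(c(u)+c(v))/2$, and let $d_W$ be the shortest path metric of $G[W]$. A tree $T$ satisfies
$$c(V(T))\le 2\,\mathrm{length}(T)+\max_{v\in V(T)}c(v). \tag{2}$$

**Level Sets.** Let $f:W\to\mathbb R$ be $1$-Lipschitz for $d_W$. Assign to each $v\in W$ the interval $I_v=[f(v)-c(v)/2,\ f(v)+c(v)/2]$, and put
$$X_t=\{v\in W:t\in I_v\}.$$
Adjacent vertices have intersecting intervals. Hence no edge joins a vertex whose interval lies strictly below $t$ to one whose interval lies strictly above $t$. Moreover, for every interval $J$,
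$$\int_J c(X_t)\,dt=\sum_{v\in W}c(v)\,|I_v\cap J|. \tag{3}$$

**Sparse Covers.** A $(\beta,s,\Delta)$-*sparse cover* of a metric space is a family of clusters of diameter at most $\Delta$ such that each ball of radius $\Delta/\beta$ lies in a cluster and each point lies in at most $s$ clusters. We use the following result only for Theorem 1.4.

**Theorem 2.1** ([CF25]). *For every $\Delta>0$, the shortest path metric of an edge-weighted $K_h$-minor-free graph has a $(9,O(h^4),\Delta)$-sparse cover. It can be constructed in expected polynomial time.*

Edges of length zero can be contracted before applying this theorem.

### 2.1 From Cheap Cuts to Concentration

**Definition 2.2.** A *piece* of $W$ is a pair $(D,F)$ with $F\subseteq D\subseteq W$ and $D\neq\emptyset$, such that $\mathrm{vol}(D\setminus F)\le1/2$ and no edge joins $D\setminus F$ to $W\setminus D$. A piece is a *cheap cut* if $c(F)\le h\cdot\mathrm{vol}(D)$.

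For example, $(\{v\},\{v\})$ is a cheap cut whenever $c(v)\ge r$.

**Lemma 2.3.** *Suppose $c(v)<r$ on $W$, and let $f:W\to\mathbb R$ be $1$-Lipschitz with $\nu_W$-median $m$. In polynomial time we can either find a cheap cut of $W$ or conclude that*
$$\nu_W(|f-m|\ge t)\le 2\sqrt e\,e^{-ht}\quad\text{for all }t\ge0.$$
*In the second case, $\mathrm{Var}_{\nu_W}(f)\le 9r^2$.*

*Proof.* Assume $m=0$. For $t\ge0$, let $A_t$ be the set of vertices whose interval lies strictly above $t$, and let $D_t=A_t\cup X_t$. We have $f>0$ on $A_t$, so $\mathrm{vol}(A_t)\le1/2$. Thus $(D_t,X_t)$ is a piece whenever $D_t\ne\emptyset$. There are $O(n)$ distinct such pairs, and we check all of them.

If none is cheap, then $c(X_t)\ge h\,\mathrm{vol}(D_t)$ for all $t\ge0$. Put $\Phi(t)=\int_t^\infty c(X_s)\,ds$. By (3),
$$\mathrm{vol}(A_t)\le\Phi(t)\le\mathrm{vol}(D_t).$$
The function $\Phi$ is continuous and piecewise linear, and $-\Phi'\ge h\Phi$ almost everywhere. It follows that $\nu_W(A_t)\le e^{-ht}$.

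Every vertex with $f(v)\ge t+r/2$ lies in $A_t$. Hence $\nu_W(f\ge t)\le\sqrt e\,e^{-ht}$ for $t\ge r/2$, and this is trivial for smaller $t$. Applying the same argument to $-f$ gives the tail bound. Finally,
$$\mathrm{Var}(f)\le \mathbb E f^2\le\int_0^\infty 4\sqrt e\,t\,e^{-ht}\,dt=4\sqrt e\,r^2\le 9r^2.\qquad\square$$

## 3 Separators and Sparsest Cut

### 3.1 Proof of Theorem 1.3

We use the following algorithmic form of Lemma 1.5, proved in Section 4.

**Lemma 3.1.** *Let $G[W]$ be connected, with $c(v)<r$ on $W$. Let $U_1,\dots,U_q\subseteq W$, where $q\le h$ and $\mathrm{vol}(U_i)\ge r$ for all $i$. In time polynomial in $n$ we can find either a cheap cut of $W$, or a tree in $G[W]$ of length at most $68$ that meets every $U_i$.*

If running time is ignored, Lemmas 2.3 and 1.5 give this immediately, with length at most $\pi\cdot3r\cdot h=3\pi$.

**Lemma 3.2.** *Assume (1). In polynomial time we can find either a $K_h$ minor, or a set $S$ with $c(S)\le143h$ such that every component of $G-S$ has volume at most $1/2$.*

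*Proof.* Put $\sigma=141$. We maintain a connected set $W$ with $\mathrm{vol}(W)>1/2$, a set $Z$, and sets $B_1,\dots,B_q\subseteq V\setminus W$ with $q<h$. They satisfy the following invariants.

1. $B_1,\dots,B_q$ are the branch sets of a $K_q$ minor.
2. $N(W)\subseteq Z\cup B_1\cup\dots\cup B_q$.
3. $c(N(W)\cap B_i)\le\sigma$ for every $i$.
4. $c(Z)\le h\cdot\mathrm{vol}(V\setminus W)$.

If no component of $G$ has volume above $1/2$, return $S=\emptyset$. Otherwise start with that component as $W$, with $Z=\emptyset$ and $q=0$.

**One round.** Let $N_i$ be the set of vertices of $W$ with a neighbor in $B_i$. First drop every $B_i$ for which $N_i=\emptyset$. This preserves the invariants. For each remaining $i$, define
$$P_i(t)=\{v\in W: d_W(N_i,v)-c(v)/2\le t\},\qquad U_i=P_i(r).$$
We choose a piece $(D,F)$ of $W$ by the first of the following cases that applies.

*Case A: some $v\in W$ has $c(v)\ge r$.* Take the cheap cut $(\{v\},\{v\})$ and add $v$ to $Z$.

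*Case B: some $U_i$ has volume less than $r$.* Consider the level sets of $f=d_W(N_i,\cdot)$. By (3),
$$\int_0^r c(X_t)\,dt\le\mathrm{vol}(U_i)<r,$$
so $c(X_t)<1$ for some $t\in[0,r]$. Take $(D,F)=(P_i(t),X_t)$, and add $D$ to $B_i$. This is a piece, because $\emptyset\neq N_i\subseteq D\subseteq U_i$ and $r\le 1/2$.

The enlarged $B_i$ is connected. Indeed, if $v\in P_i(t)\setminus N_i$, then the predecessor of $v$ on a shortest path from $N_i$ also lies in $P_i(t)$. Since $N_i\subseteq D$, every vertex of the enlarged $B_i$ with a neighbor in $W\setminus D$ lies in $F$.

*Case C: otherwise.* Apply Lemma 3.1 to $U_1,\dots,U_q$. If it returns a cheap cut $(D,F)$, take that piece and add $F$ to $Z$.

Otherwise it returns a tree. Each vertex of $U_i$ is within distance $3r/2$ of $N_i$. So we can extend the tree to one of length at most $70$ that meets every $N_i$. Its vertex set $T$ has $c(T)\le\sigma$ by (2). Add $T$ as a new branch set, which is adjacent to all the others. If there are now $h$ branch sets, return the minor. If not, take $(D,F)=(T,T)$.

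**Continuing.** Suppose $G[W\setminus D]$ has a component $W'$ of volume above $1/2$. We replace $W$ by $W'$ and check the invariants.

Invariant 1 was checked in each case. Invariant 2 holds because $N(W')\subseteq N(W)\cup F$, and $F$ was added to $Z$ or to a branch set. For invariant 3, a new or enlarged branch set meets $N(W')$ only in $F$, which has cost at most $\sigma$. The boundaries of the other branch sets can only shrink. For invariant 4, whenever $Z$ grows, its cost increases by at most $h\,\mathrm{vol}(D)$, and all of $D$ leaves $W$.

**Stopping.** If there is no such $W'$, return $S=N(W)\cup F$. Each component of $G-S$ lies in $V\setminus W$, or lies in $D\setminus F$, or is a component of $G[W\setminus D]$. In each case its volume is at most $1/2$. The invariants at the start of the round give $c(N(W))\le h+(h-1)\sigma$. Also $c(F)\le\max(h,\sigma)$. Therefore $c(S)\le(\sigma+2)h=143h$.

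Each round removes a vertex from $W$, so there are at most $n$ rounds. $\square$

*Proof of Theorem 1.3.* If $c=0$, return $S=V$. Otherwise raise every cost to at least $\|c\|_2/\sqrt n$. This at most doubles the total volume. After rescaling the costs, (1) now holds in every nonempty induced subgraph.

Start with $S=\emptyset$. While $G-S$ has a component $H$ with $\mu(H)>\mu(V)/2$, apply Lemma 3.2 to $H$. Return the minor if one is found, and otherwise add the resulting set to $S$. Before rescaling, that set has cost at most $143h\sqrt{\mathrm{vol}(H)}$.

There is at most one such component at any time. The next one lies inside $H$ and has at most half its volume. So the process stops within $n$ iterations, with total cost at most
$$143h\cdot\sqrt2\,\|c\|_2\sum_{j\ge0}2^{-j/2}=O(h\|c\|_2).\qquad\square$$

### 3.2 Proof of Theorem 1.4

We first turn a sparse cover into a random Lipschitz function.

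**Lemma 3.3.** *Let $\varepsilon=1/24$, and let $(V,\rho)$ be a finite pseudometric space with a $(\beta,s,\varepsilon^2)$-sparse cover. Suppose vectors $x_v$ satisfy $\|x_v\|\le2$ and $\|x_u-x_v\|^2\le\rho(u,v)$. Put $M=\sqrt{8\ln(48s)}$.*

*Then we can sample a function $f:V\to[2M,4M]$ that is always $O(\beta M)$-Lipschitz and satisfies $\mathbb E|f(u)-f(v)|\ge1/896$ whenever $\|x_u-x_v\|\ge1/2$.*

*Proof.* For each cluster $C$, let $z_C$ be the vector of one of its points, and put
$$b_C(v)=\min\{1,\ \beta\varepsilon^{-2}\rho(v,V\setminus C)\},$$
where $\rho(v,\emptyset)=\infty$. Let $\psi(t)=\max(-M,\min(M,t))$. For a standard Gaussian vector $g$, define
$$f_g(v)=\max_C\big[\psi(\langle g,z_C\rangle)+3M\,b_C(v)\big].$$
This function is $3M\beta\varepsilon^{-2}$-Lipschitz in $v$ and $2$-Lipschitz in $g$.

For each $v$, some cluster has $b_C(v)=1$, so $f_g(v)\in[2M,4M]$. A cluster that does not contain $v$ contributes at most $M$. Hence the maximum is attained only at clusters that contain $v$.

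For almost every $g$, the gradient $\nabla_g f_g(v)$ therefore equals $0$ or $z_C$ for a cluster $C\ni v$. It equals such a $z_C$ unless $|\langle g,z_{C'}\rangle|\ge M$ for some cluster $C'\ni v$. That exception has probability at most $2se^{-M^2/8}=\varepsilon$. Also, $\|z_C-x_v\|\le\varepsilon$ when $v\in C$. By Gaussian integration by parts, the vector
$$y_v:=\mathbb E[g\,f_g(v)]=\mathbb E[\nabla_g f_g(v)]$$
satisfies $\|y_v-x_v\|\le\varepsilon+2\varepsilon=1/8$.

Now suppose $\|x_u-x_v\|\ge1/2$, so that $\|y_u-y_v\|\ge1/4$. Let $\gamma$ be the component of $g$ in the direction of $y_u-y_v$. Put $Y=f_g(u)-f_g(v)$ and $Y_0=Y-\mathbb EY$. Then $\mathbb E[\gamma Y_0]\ge1/4$. Since $Y$ is $4$-Lipschitz in $g$, the Gaussian Poincaré inequality gives $\mathbb EY_0^2\le16$.

Split according to whether $|\gamma|\le56$. By Cauchy–Schwarz and $\mathbb E\gamma^4=3$,
$$\frac14\le56\,\mathbb E|Y_0|+\frac{4\sqrt3}{56}\le112\,\mathbb E|Y|+\frac18.$$
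Thus $\mathbb E|Y|\ge1/896$. $\square$

*Proof of Theorem 1.4.* We may assume that $G$ is connected. Let $w$ be the capacities, and let $u,v$ be independent uniformly random vertices. Normalize the sparsity of a cut as its capacity divided by the probability that it separates $u$ from $v$.

The relaxation minimizes $\sum_{e}w(e)d(e)$ over all $d(a,b)=\|x_a-x_b\|^2$ that satisfy the triangle inequality and $\mathbb E\,d(u,v)=1$. Its value $\mathrm{SDP}$ is at most the optimal sparsity. Fix an optimal solution, and let $\rho$ be the shortest path metric of $G$ with edge lengths $d(e)$. Then $d\le\rho$.

Suppose $f$ is $\Lambda$-Lipschitz for $\rho$. Integrating over thresholds $t$ shows that some cut $\{f>t\}$ has sparsity at most
$$\frac{\Lambda\cdot\mathrm{SDP}}{\mathbb E|f(u)-f(v)|}.$$
It suffices to find such an $f$ with $\Lambda=O(\sqrt{\log h})$ and $\mathbb E|f(u)-f(v)|=\Omega(1)$.

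Choose a vertex $o$ with $\mathbb E\,d(o,v)\le1$. The set $R=\{a:d(o,a)\le2\}$ contains at least half of the vertices. Put $f_0=d(\cdot,R)$, which is $1$-Lipschitz. If $\mathbb Ef_0(u)\ge1/16$, then $\mathbb E|f_0(u)-f_0(v)|\ge1/32$, and we are done.

Otherwise let $R'=\{a:d(o,a)\le3\}$. For $a\notin R'$ we have $f_0(a)\ge1$, and so
$$\mathbb E_v\,d(a,v)\le d(a,o)+1\le f_0(a)+3\le4f_0(a).$$
Pairs with an endpoint outside $R'$ thus contribute at most $8\,\mathbb Ef_0(u)\le1/2$ to $\mathbb E\,d(u,v)$. Distances within $R'$ are at most $6$. Consequently
$$\Pr[u,v\in R'\text{ and }d(u,v)\ge1/4]\ge1/24.$$

Translate so that $x_o=0$, and project every vector onto the ball of radius $2$. This fixes the vectors of $R'$ and increases no distance. Theorem 2.1 and Lemma 3.3 now give a random $O(\sqrt{\log h})$-Lipschitz function $f$ for which $\mathbb E_{u,v}|f(u)-f(v)|$ has mean at least $1/(24\cdot896)$. This quantity never exceeds $2M$, so an expected $O(M)$ samples suffice to reach half of that bound. $\square$

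## 4 Short Trees in Concentrated Graphs

Fix a connected graph with edge lengths, a probability measure $\nu$ on its vertices, and sets $U_1,\dots,U_q$ of positive measure. For $I\subseteq[q]$, let
$$L_I(v)=\text{the minimum length of a tree that contains $v$ and meets $U_i$ for all $i\in I$}.$$
Each $L_I$ is $1$-Lipschitz, because a tree through $v$ extends along an edge to any neighbor of $v$. Also $L_\emptyset=0$.

### 4.1 The Steiner Inequality

The next lemma implies Lemma 1.5. It assumes concentration only for the functions $L_I$.

**Lemma 4.1.** *If $\mathrm{Var}_\nu(L_I)\le\lambda^2$ for every $I\subseteq[q]$, then*
$$\mathbb E_{v\sim\nu}L_{[q]}(v)\le\pi\lambda\Big(\sum_{i=1}^q\frac1{\nu(U_i)}\Big)^{1/2}.$$

*Proof.* Put $\bar L(I)=\mathbb E_{v\sim\nu}L_I(v)$. Fix $p\in(0,1)$, and let the random set $I$ contain each index independently with probability $p$. Define
$$\delta_i(p)=\mathbb E_I\big[\bar L(I\cup\{i\})-\bar L(I\setminus\{i\})\big],\qquad \chi_i=\frac{\mathbf 1[i\in I]-p}{\sqrt{p(1-p)}}.$$
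The variables $\chi_i$ are orthonormal. Conditioning on the other indices shows that every function $\Psi$ of $I$ satisfies
$$\mathbb E_I[\chi_i\Psi(I)]=\sqrt{p(1-p)}\ \mathbb E_I\big[\Psi(I\cup\{i\})-\Psi(I\setminus\{i\})\big].$$

Fix a vertex $v$, and take $\Psi_v(I)=\bar L(I)-L_I(v)$. If $v\in U_i$, then every tree through $v$ already meets $U_i$. Hence $L_{I\cup\{i\}}(v)=L_{I\setminus\{i\}}(v)$, which gives
$$\mathbb E_I[\chi_i\Psi_v(I)]=\sqrt{p(1-p)}\,\delta_i(p)\qquad\text{whenever }v\in U_i.$$
By Bessel's inequality,
$$p(1-p)\sum_{i:\,v\in U_i}\delta_i(p)^2\le\mathbb E_I\,\Psi_v(I)^2.$$
Averaging over $v\sim\nu$, we obtain
$$p(1-p)\sum_{i=1}^q\nu(U_i)\,\delta_i(p)^2\le\mathbb E_I\,\mathrm{Var}_\nu(L_I)\le\lambda^2.$$

The expectation of $\bar L(I)$ is multilinear in the $q$ inclusion probabilities, and its $i$-th partial derivative is $\delta_i(p)$. This is the Margulis–Russo formula. Together with Cauchy–Schwarz it gives
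$$\frac{d}{dp}\,\mathbb E_I\bar L(I)=\sum_{i=1}^q\delta_i(p)\le\frac{\lambda}{\sqrt{p(1-p)}}\Big(\sum_{i=1}^q\frac1{\nu(U_i)}\Big)^{1/2}.$$
Integrate from $0$ to $1$, using $\bar L(\emptyset)=0$ and $\int_0^1 dp/\sqrt{p(1-p)}=\pi$. $\square$

### 4.2 The Algorithm

We now prove Lemma 3.1. We work in $G[W]$ with $\nu=\nu_W$, and we put $k=\lceil\ln(7n)\rceil$. To *test* a function means to apply Lemma 2.3 to it. If any test finds a cheap cut, we return that cut. So assume that none does.

**Claim 4.2.** *Given $j\le4k$ nonempty sets $Y_1,\dots,Y_j\subseteq W$, in polynomial time we can find a tree that meets all of them and has length at most $3\pi r\big(\sum_i1/\nu(Y_i)\big)^{1/2}$.*

*Proof.* Compute all the functions $L_I$ for these sets, together with optimal trees, by the Dreyfus–Wagner recursion [DW71]. It starts from $L_{\{i\}}(v)=d_W(v,Y_i)$, and for $|I|\ge2$ it uses
$$L_I(v)=\min_{u\in W,\ \emptyset\ne J\subsetneq I}\big[d_W(v,u)+L_J(u)+L_{I\setminus J}(u)\big].$$
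This takes time $3^{j}\,\mathrm{poly}(n)$, which is polynomial in $n$. Test each $L_I$, and apply Lemma 4.1 with $\lambda=3r$. $\square$

**Claim 4.3.** *Given $j\ge4k$ sets, each of measure at least $1/h$, in polynomial time we can find a tree of length at most $27rk\sqrt{h/j}$ that meets at least $k$ of them.*

*Proof.* If some vertex lies in $k$ of the sets, return that vertex. Otherwise we form $k$ disjoint subfamilies, each with a union of measure at least $\tau=j/(8kh)$.

Build the subfamilies one at a time. Suppose the current union $Y$ has $\nu(Y)<\tau$ and at least $j/2$ sets are unused. Each vertex lies in fewer than $k$ sets, so some unused set $U$ has
$$\nu(U\cap Y)\le\frac{k\tau}{j/2}=\frac1{4h}.$$
Adding $U$ increases $\nu(Y)$ by at least $1/(2h)$. A subfamily is therefore complete after at most $\lceil j/(4k)\rceil\le j/(2k)$ additions. All $k$ subfamilies use at most $j/2$ sets, so enough sets stay unused throughout.

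Apply Claim 4.2 to the $k$ unions. The resulting tree meets $k$ distinct sets and has length at most
$$3\pi r\sqrt{k/\tau}=3\pi\sqrt8\,rk\sqrt{h/j}\le27rk\sqrt{h/j}.\qquad\square$$

*Proof of Lemma 3.1.* We have $\nu(U_i)\ge1/h$ for all $i$. If $q<4k$, Claim 4.2 gives a tree of length at most $3\pi$. So assume $4k\le q\le h$.

Fix $v_0\in W$ and test $f=d_W(v_0,\cdot)$, with median $m$. By (1), every vertex has measure at least $1/(2n)$, and this exceeds $2\sqrt e\,e^{-k}$. Lemma 2.3 thus gives $|f-m|<rk$ everywhere. Since $f(v_0)=0$, every vertex is within distance $2rk$ of $v_0$.

Keep a list that initially contains all the sets $U_i$. While it contains $j\ge4k$ sets, apply Claim 4.3, join the resulting tree to $v_0$ by a shortest path, and remove from the list exactly $k$ sets that the tree meets. This step adds length at most
$$29rk\sqrt{h/j}\le29r\sqrt h\sum_{i=j-k+1}^{j}i^{-1/2}.$$
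Different steps use disjoint ranges of $i$. Together they add at most $29r\sqrt h\cdot2\sqrt h=58$.

Apply Claim 4.2 to the remaining sets, and join that tree to $v_0$ as well. This adds at most $3\pi+2rk\le3\pi+1/2<10$. Any spanning tree of the union has length at most $68$ and meets every $U_i$. $\square$

## 5 Applications

### 5.1 Treewidth and Treedepth

Remove a balanced separator and recurse on the components. Along each branch of the recursion, the separator sizes sum to at most $O(h)\sum_{j\ge0}\sqrt{n/2^j}$. This gives the following.

**Corollary 5.1.** *Every $n$-vertex $K_h$-minor-free graph has treedepth and treewidth $O(h\sqrt n)$. Decompositions attaining these bounds can be computed in polynomial time.*

Standard dynamic programming then solves problems such as maximum independent set in time $2^{O(h\sqrt n)}\mathrm{poly}(n)$.

### 5.2 Clique Minors in Expanders

**Corollary 5.2.** *Let $0<\varphi\le1$, and suppose $|N(A)|\ge\varphi|A|$ whenever $|A|\le n/2$. Then $G$ has a clique minor of order $\Omega(\varphi\sqrt n)$, which can be found in polynomial time.*

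*Proof.* Let $S$ be a balanced separator with $|S|<n/4$. Some union $A$ of components of $G-S$ has between $n/4$ and $n/2$ vertices, and $N(A)\subseteq S$. Hence every balanced separator has size at least $\varphi n/4$. If $h$ is at most a sufficiently small constant times $\varphi\sqrt n$, the algorithm of Theorem 1.3 must return a minor. $\square$

The bound is linear in the expansion and needs no assumption on the degrees.

### 5.3 Edge Separators

Take $c(v)=\deg(v)$ in Theorem 1.3, and delete all edges incident to $S$.

**Corollary 5.3.** *In a $K_h$-minor-free graph with $n\ge2$ vertices, one can delete $O\big(h\sqrt{\sum_v\deg(v)^2}\big)$ edges so that every component has at most $n/2$ vertices.*

Gazit and Miller [GM90] proved a bound of this form for planar graphs.

### 5.4 Stochastic Separators and Flow Congestion

The dual of Theorem 1.3 is a statement about random decompositions.

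**Corollary 5.4.** *Let $G$ be an $n$-vertex $K_h$-minor-free graph, with $n\ge2$.*

1. *There is a distribution over balanced separators $S$ with $\sum_v\Pr[v\in S]^2=O(h^2)$.*
2. *Suppose one unit of flow is routed between every pair of vertices. Let $\mathrm{con}(v)$ be the total flow on paths that contain $v$. Then $\|\mathrm{con}\|_2=\Omega(n^2/h)$.*

*Proof.* Let $p$ be the point of minimum Euclidean norm in the convex hull of the indicator vectors of balanced separators. Every balanced separator $S$ satisfies $p(S)\ge\|p\|_2^2$. Theorem 1.3 with $c=p$ gives one with $p(S)=O(h\|p\|_2)$. Therefore $\|p\|_2=O(h)$, which proves the first statement.

For the second, let $S$ be any balanced separator. At least $n^2/4$ pairs of vertices do not lie in a common component of $G-S$, and all of their flow meets $S$. Theorem 1.3 with $c=\mathrm{con}$ gives $n^2/4\le O(h\|\mathrm{con}\|_2)$. $\square$

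The second statement is the congestion bound underlying the eigenvalue estimates of Biswal, Lee and Rao [BLR10], here with a dependence on $h$ that has no logarithmic factor.
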